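\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{1_{i\,\mathrm{active}}}

\begin{document}

\title{Hydrodynamic limit for a conservative spin system with coexisting phases: Mullins--Sekerka flow at fixed temperature}
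\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study unbounded spins on a planar lattice under Kawasaki dynamics, when the chemical potential at each site is the spin of a nearest-neighbour kinetic Ising model. The temperature is low but fixed, and the mean spin lies in the coexistence region. We prove that on the time scale $N^3$ the phase boundaries move by the anisotropic Mullins--Sekerka flow, with the exact Ising surface tension, for as long as this flow is smooth. No parameter of the model depends on the system size $N$. The main step is a derivation of the Gibbs--Thomson law from entropy bounds, valid for all times. It consists in sliding a lattice defect along each contour, which gives a conservation law accurate enough to detect a chemical potential of order $1/N$. No mixing time estimate is used.

\medskip
{\footnotesize\noindent\emph{MSC:} Primary 60K35; secondary 82C24, 82C20, 35R35.\newline
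\emph{Keywords:} Hydrodynamic limit; Kawasaki dynamics; Phase coexistence; Mullins--Sekerka flow; Gibbs--Thomson law.}
\end{abstract}

\tableofcontents

\section{Introduction and Background}

This paper deals with conservative spin systems whose free energy is not strictly convex. It addresses two questions: which macroscopic motion is seen once the phases have separated, and how the tension of an interface can be identified out of equilibrium.

\subsection{Hydrodynamic limits and phase coexistence}

Building on the two-scale approach of [GOVW], Fathi and Menz [FM] showed that Kawasaki dynamics for the Hamiltonian $\sum\psi(x_i)+a_ix_i$ converges, on the time scale $N^2$, to an equation $\partial_t\zeta=\Delta\varphi'(\zeta)$. Their argument and the later developments in [DMOW] and [KMN] rest on uniform convexity of a coarse-grained Hamiltonian. This excludes phase separation, which is the phenomenon that Kawasaki dynamics is mostly used to model.

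The entropy method of [GPV] does allow phase transitions [R]. But $\varphi'$ is then constant on the coexistence interval, so every mixture of the pure phases is a stationary solution. Phase boundaries are expected to move only at times of order $N^3$, according to the flow of Mullins and Sekerka [MS]; see Spohn [S]. This flow is the basis of the classical theory of coarsening.

The flow has been derived rigorously from the Cahn--Hilliard equation [ABC, C], and formally from particle systems with Kac potentials [GL]. For non-conservative Ising dynamics, motion by curvature has been obtained with Kac potentials [DOPT] and at zero temperature [LST]. We know of no derivation of the Mullins--Sekerka flow from a short-range dynamics at a fixed positive temperature, and we give one here.

Our model is that of [FM] in two dimensions, with quadratic $\psi$, except that the chemical potentials $a_i=-\sigma_i$ interact and evolve as Ising spins. It is a lattice version of Model C of [HH]. A similar coupling, with Kac interactions, appears in [BBR].

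\subsection{The Gibbs--Thomson law}

The difficult part of the limit is the boundary condition, which equates the chemical potential with the curvature of the interface. Both are of order $1/N$ in lattice units, while the interface is rough at order one. Local equilibrium therefore says nothing about this law. One could try to equilibrate mesoscopic pieces of the interface, but even a polynomial bound on their mixing time is very recent [GG].

We proceed differently. Insert one extra step into a contour and slide it along. This translates the arc behind it, and the Gibbs weight, suitably corrected, is almost exactly preserved. Out of equilibrium, the density of such defects can therefore only vary along the contour through the work done by the chemical potential. This is a conservation law whose terms are of order one, so a law of large numbers suffices to identify them. Defects of displacement $a$ have density $e^{a\cdot\nabla\tau}$, where $\tau$ is the surface tension, and the conservation law becomes the Gibbs--Thomson law.

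Several ingredients have known antecedents. Moving a chain by a travelling defect is de Gennes' reptation [dG]. Contour weights, skeletons and regular points come from [DKS, PV, CIV], and interfaces are also separated from bubbles of logarithmic size in [GG]. The passage from canonical to grand canonical measures is in the spirit of [Ge]. The final uniqueness argument adapts the relative energy method of [FHLS], including its distinction between good and bad times.

Section 2 describes the model and states the results. Section 3 proves a covariance estimate, Section 4 the Gibbs--Thomson law, and Section 5 the hydrodynamic limit. Appendix A treats a single infinite contour, and Appendix B lists the classical facts that we use.

\bigskip
{\Large\textbf{Notations}}

\begin{itemize}
\item $\LL$ is the triangular lattice with cells of area one, $\LL_N=\LL/N\LL$ and $\T=\R^2/\LL$.
\item $V$ is the set of the six shortest vectors of $\LL$, and $\|\cdot\|$ is the norm whose unit ball is their convex hull. Also $a\wedge b=a_1b_2-a_2b_1$.
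\item $\sigma^i$ is $\sigma$ with the spin at $i$ flipped, and $\nabla_i\phi(\sigma)=\phi(\sigma^i)-\phi(\sigma)$.
\item $\bar x(\phi)=N^{-2}\sum_i\phi(i/N)x_i$ is the empirical measure.
\item $C$ and $c$ are positive constants independent of $N$, and $c_0$ is a large absolute constant. All three may change between occurrences.
\item $N^\eps$ is any factor bounded by $CN^{c_0/\beta}$. It absorbs powers of $\log N$.
\end{itemize}

\section{Framework and Main Results}

\subsection{Microscopic and macroscopic scales}

A configuration consists of $\sigma\in\{-1,1\}^{\LL_N}$ and of $x\in\R^{\LL_N}$ with fixed mean $N^{-2}\sum x_i=m$. The Hamiltonian is
\[
H(\sigma,x)=\sum_i\frac12(x_i-\sigma_i)^2-\beta\sum_{i\sim j}\sigma_i\sigma_j .
\]
Throughout, $\beta\ge\beta_0$ is fixed, where $\beta_0$ is a large absolute constant. Let $\mu$ be the Ising measure on $\LL_N$ and $m_*$ the spontaneous magnetization. We normalize the canonical ensemble as
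\[
\mm(\sigma,dx)=\mu(\sigma)(2\pi)^{-(N^2-1)/2}e^{-|x-\sigma|^2/2}\,dx .
\]
Its marginal is $\mu(\sigma)e^{-\lambda^2/2}$, where $\lambda=\lambda(\sigma):=N(m-N^{-2}\sum\sigma_i)$. In particular its mass is at most one.

The dual of $\LL$ is the hexagonal lattice, whose edges we give length $1/2$. Its vertices are black or white. The black ones form a translate of $\LL$, on which the graph distance is $\|\cdot\|$. The set $\partial\sigma$ of edges separating opposite spins is a disjoint union of simple loops, the \emph{contours}, which we orient with the plus spins on the left. Thus
\[
\mu(\sigma)\propto\xi^{|\partial\sigma|},\qquad \xi:=e^{-4\beta}.
\]
We use two intermediate scales,
\[
\ell:=\lceil K\beta^{-1}\log N\rceil,\qquad R:=N^{1/5},
\]
where the absolute constant $K$ is large and is chosen before $\beta_0$. Then $\xi^\ell\le N^{-4K}$, while $c_0^\ell\le N^\eps$.

A contour is \emph{small} if its length is at most $\ell$, \emph{large} otherwise, and \emph{long} if its length is at least $\sqrt N$. Let $\Gamma=\Gamma(\sigma)$ be the configuration left when the small contours are erased. We identify it with its family of contours, and write $\mu_\Gamma$ for $\mu$ conditioned on $\Gamma$.

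We shall have $|\Gamma|\le C_1N$ up to exponentially small probabilities (Lemma \ref{apriori}). On this event there are two macroscopic variables.

(i) $\chi_N\in L^1(\T)$ is the indicator of the plus region of $\Gamma$, rescaled by $1/N$. It is bounded in $BV$.

(ii) $\pi_N$ records the long contours as parametrized curves. Let $\mathcal K$ be the space of pairs $(L,\gamma)$, with $0\le L\le C_1$ and $\gamma:\R\to\T$ a $2$-Lipschitz, $L$-periodic curve, constant if $L=0$. It is compact for the metric
\begin{equation}\label{metric}
|L-\tilde L|+\int\dist(\gamma(s),\tilde\gamma(s))\,e^{-|s|}ds .
\end{equation}
A contour of length $NL$, read from one of its black vertices, gives a point of $\mathcal K$ by rescaling and linear interpolation between black vertices. We let $\pi_N$ be $1/N$ times the sum of the corresponding Dirac masses, over all black vertices of long contours. Measures on $\mathcal K$ carry the bounded Lipschitz metric.

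The pairs $(\chi_N,\pi_N)$ lie in a compact set. For any limit $(\chi,\pi)$, the restriction of $\pi$ to $\{L>0\}$ equals $\sum_j\int_0^{L_j}\delta_{(L_j,\gamma_j(s+\cdot))}ds$ for countably many closed curves $\gamma_j$, the \emph{curves of $\pi$}. Contours shorter than $\delta N$ enclose a total area $O(\delta N^2)$, so for smooth vector fields $B$
\begin{equation}\label{stokes}
\int_\T\chi\curl B=\sum_j\oint_{\gamma_j}B .
\end{equation}

\subsection{A covariance estimate}

As in the two-scale approach, the microscopic and coarse-grained variables interact through a covariance. For a small loop $\gamma$ disjoint from $\partial\sigma$, let $\nabla_\gamma\phi(\sigma)$ be the change of $\phi$ when the spins inside $\gamma$ are flipped. Set $\nabla_\gamma\phi(\sigma)=0$ for other loops.

\begin{prop}\label{covprop}
Assume that $|\nabla_\gamma\psi|\le|\gamma|$ for all $\gamma$, and that $\nabla_\gamma\psi=0$ unless $\gamma$ meets a given set $B$. Then for every $\Gamma$ and $\phi$,
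\[
|\cov_{\mu_\Gamma}(\phi,\psi)|\le2\sum_\gamma|\gamma|\,(c_0\xi)^{\dist(\gamma,B)}\,\xi^{|\gamma|}\,\mu_\Gamma|\nabla_\gamma\phi| .
\]
\end{prop}

The estimate is in $L^1$ with respect to $\phi$, like the asymmetric Brascamp--Lieb inequality of [MO]. This matters because $\phi$ will be a density of size up to $e^{CN}$.

\subsection{The Gibbs--Thomson law for Kawasaki dynamics}

Let $(Ax)_i=3^{-1/2}\sum_{j\sim i}(x_i-x_j)$, so that $N^2A$ approximates $-\Delta$. The dynamics, accelerated by $N^3$, is
\begin{equation}\label{dyn}
dx=-N^3A\nabla_xH\,dt+\sqrt{2N^3A}\,dB_t,\qquad \sigma\to\sigma^i\text{ at rate }N^3c_i,
\end{equation}
where $c_i=\min(1,e^{-\nabla_iH})$. It is reversible for $\mm$. Write $f_t\mm$ for the law at time $t$, and $\mathcal F(f)=N^{-1}\int f\log f\,d\mm\ge0$. We assume
\begin{equation}\label{hyp}
|m|<m_*,\qquad f_0\le e^{C_0N}.
\end{equation}
The second condition says that the initial state has a cost of surface order. It propagates in time, and the entropy production inequality reads
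\begin{equation}\label{prod}
\mathcal F(f_t)+N^2\int_0^t\!\!\int\Big(\frac{\langle A\nabla_xf,\nabla_xf\rangle}{f}+\sum_ic_i(\nabla_i\sqrt f)^2\Big)d\mm\,ds\le\mathcal F(f_0)\le C_0 .
\end{equation}

Fix $T>0$. Let $g(t,\cdot)\mu$ be the law of $\sigma$ at time $t$, and let $\E$ denote integration against $g\,d\mu\,dt$ on $[0,T]$. The rescaled chemical potential $u_N=u_N(t,\sigma)$ is the piecewise linear function on $\T$ whose value at $i/N$ is the conditional expectation of $N(x_i-\sigma_i)$ given $\sigma$. Its spatial mean is $\lambda$.

Let $\tau$ be the Ising surface tension, viewed as a norm on tangent vectors (Appendix B). For an oriented curve with unit tangent $\mathrm t$ and right-hand normal $\mathrm n$, define $\kappa_\tau$ by
\[
\frac{d}{ds}\nabla\tau(\mathrm t)=-\kappa_\tau\,\mathrm n ,
\]
where $s$ is arclength. Thus $\kappa_\tau$ is the curvature multiplied by the stiffness.

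\begin{thm}\label{GT}
Assume \eqref{hyp}. Every sequence $N\to\infty$ has a subsequence along which the image of $\E$ under $(t,\chi_N,\pi_N)$ converges to a measure $\Q=dt\,\Q_t$, and there is a $\Q$-integrable function $u=u(t,\chi,\pi)\in H^1(\T)$ with the following properties.

(i) For $\Psi$ continuous and $\phi$ smooth with mean zero, $\E[\Psi\int u_N\phi]\to\Q[\Psi\int u\phi]$. For every $t_0$, $\Q[1_{t\le t_0}\|\nabla u\|_2^2]\le\liminf\E[1_{t\le t_0}\|\nabla u_N\|_2^2]$.

(ii) $\Q$-almost surely, $\pi$ has finitely many curves. Each is of class $H^2$ in arclength and satisfies
\[
\kappa_\tau=2m_*u .
\]
\end{thm}

This holds for all times, through any changes of topology, and the initial data need not be well prepared.

\subsection{Hydrodynamic limit}

\begin{defn}
A smooth family $(E_t)_{t\le T}$ of open subsets of $\T$, with smooth non-empty boundaries $\Sigma_t$, is a classical solution of the Mullins--Sekerka flow if $\zeta_t^*:=m_*(2\cdot1_{E_t}-1)$ satisfies, for some continuous $u^*$,
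\begin{equation}\label{MS}
\partial_t\zeta^*=\Delta u^*\ \text{ in }\T,\qquad 2m_*u^*=\kappa_\tau\ \text{ on }\Sigma_t .
\end{equation}
\end{defn}

In other words, $u^*$ is harmonic off $\Sigma_t$, and the jump of its normal derivative is $2m_*$ times the normal velocity. Write $P(E)=\int_{\partial E}\tau(\mathrm t)$.

\begin{thm}\label{main}
Let $(E_t)_{t\le T}$ be a classical solution of \eqref{MS}, and let $m=\int\zeta_0^*$. Assume that $f_0\le e^{C_0N}$, that $\bar x_0(\phi)\to\int\zeta_0^*\phi$ in probability for all smooth $\phi$, and that
\[
\limsup_{N\to\infty}\mathcal F(f_0)\le P(E_0).
\]
Then, under the dynamics \eqref{dyn}, for all smooth $\phi$,
\[
\sup_{t\le T}\Big|\bar x_t(\phi)-\int\zeta_t^*\phi\Big|\longrightarrow0\quad\text{in probability.}
\]
Moreover $\chi_N\to1_{E_t}$ in $L^1$, in probability, at each time $t\le T$. Initial data satisfying the assumptions exist for every smooth $E_0$.
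\end{thm}

\begin{rmq}
Both theorems also hold for the pure Kawasaki dynamics of $x$ with Hamiltonian $-\log\sum_\sigma e^{-H(\sigma,x)}$. One draws $\sigma$ from its equilibrium law given $x$. Then $f$ does not depend on $\sigma$, \eqref{prod} holds, and the drift of $x$ is replaced by its conditional mean given $x$. Nothing else changes.
\end{rmq}

\begin{rmq}
We obtain no rate of convergence, and we do not treat the exchange dynamics of the Ising lattice gas, which is of non-gradient type. Low temperature is used to make combinatorial factors at scale $\ell$ negligible. The choice of the triangular lattice simplifies the contours, and is essential in our proof of Lemma \ref{peierls}(ii).
\end{rmq}

\section{Proof of Proposition \ref{covprop}}

\begin{proof}[Proof of Proposition \ref{covprop}]
Under $\mu_\Gamma$ the small contours form a gas of disjoint loops avoiding $\Gamma$, with activities $\xi^{|\gamma|}$. As in [FFG], let $\mathcal L$ be the reversible generator under which loops die at rate one and admissible loops are born at rate $\xi^{|\gamma|}$. Solve $-\mathcal LU=\psi-\mu_\Gamma\psi$. Then
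\[
\cov_{\mu_\Gamma}(\phi,\psi)=\sum_\gamma\xi^{|\gamma|}\mu_\Gamma[\nabla_\gamma\phi\,\nabla_\gamma U].
\]
On configurations disjoint from $\gamma$,
\[
\nabla_\gamma\psi=\nabla_\gamma U-\mathcal L^\gamma\nabla_\gamma U+\sum_{\gamma'\cap\gamma\ne\emptyset}\xi^{|\gamma'|}\nabla_{\gamma'}U,
\]
where $\mathcal L^\gamma$ is the generator in which loops meeting $\gamma$ are forbidden. Evaluating at an extremum of $\nabla_\gamma U$ gives
\[
\|\nabla_\gamma U\|_\infty\le\|\nabla_\gamma\psi\|_\infty+\sum_{\gamma'\cap\gamma\ne\emptyset}\xi^{|\gamma'|}\|\nabla_{\gamma'}U\|_\infty .
\]
Let $b$ be the maximum over $\gamma$ of $\|\nabla_\gamma U\|_\infty/(|\gamma|(c_0\xi)^{\dist(\gamma,B)})$. In the last sum, $\dist(\gamma',B)\ge\dist(\gamma,B)-|\gamma'|$. The loop $\gamma$ has $2|\gamma|$ vertices, and $\sum_{\gamma'\ni v}|\gamma'|c_0^{-|\gamma'|}\le1/4$. Hence $b\le1+b/2$.
\end{proof}

A first consequence is that the macroscopic profile is determined by $\chi_N$.

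\begin{lem}\label{apriori}
Assume \eqref{hyp} and let $\phi$ be smooth. At each time, outside an event of probability at most $Ce^{-N}$,
\[
|\Gamma|\le C_1N,\qquad|\lambda|\le C\sqrt N,\qquad\Big|\bar x(\phi)-m_*\int(2\chi_N-1)\phi\Big|\le CN^{-1/4}.
\]
\end{lem}

\begin{proof}
Since $f_t\le e^{C_0N}$, it suffices to bound the $\mm$-measure of the bad events by $Ce^{-(C_0+1)N}$. For the first, $\mu[e^{|\Gamma|}]\le2\prod_{|\gamma|>\ell}(1+(e\xi)^{|\gamma|})\le C$. For the second, use the factor $e^{-\lambda^2/2}$.

Given $\sigma$, the variable $\bar x(\phi)-\bar\sigma(\phi)$ is Gaussian with mean $O(\lambda/N)$ and variance $O(N^{-2})$. Let $\psi=N^2\bar\sigma(\phi)$, so that $|\nabla_\gamma\psi|\le C\ell|\gamma|$. Proposition \ref{covprop} gives $|\cov_{\mu_\Gamma}(e^{s\psi},\psi)|\le C|s|\ell^2N^2\mu_\Gamma e^{s\psi}$ for $|s|\le\ell^{-2}$. Integrating in $s$,
\begin{equation}\label{herbst}
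\log\mu_\Gamma e^{s(\psi-\mu_\Gamma\psi)}\le Cs^2\ell^2N^2 .
\end{equation}
Take $s=\pm N^{-1/2}$, and compute $\mu_\Gamma\psi$ up to $O(N)$ from \eqref{mag}.
\end{proof}

From now on we omit the exponentially small contributions of configurations that violate the first two bounds.

\section{Proof of Theorem \ref{GT}}

Section 4.1 states a conservation law for defects and a one-block estimate. Section 4.2 deduces the theorem from them. Sections 4.3 to 4.5 contain auxiliary results, and the two propositions are proved in Sections 4.6 and 4.7.

\subsection{Defects on a contour}

An oriented walk between black vertices is a word in the alphabet $V$, with one letter for two edges. We write $[\omega]$ for the sum of the letters of $\omega$, $r_{i,j}$ for the subword $r_i\cdots r_{j-1}$, and $\theta$ for the shift. Unless otherwise stated, $\sum_v$ runs over the black vertices of long contours. The $j$-th black vertex after $v$ is $v+j$, and $NL$ is the length of the contour of $v$.

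\begin{itemize}
\item An arc $\omega$ is \emph{wasteful} if $\|[\omega]\|\le\frac9{10}|\omega|$.
\item $\sep(v)$ is the distance from $v$ to the part of $\Gamma$ outside the arc from $v-\ell$ to $v+\ell$.
\item An index $k$ of a word $r$ is \emph{regular} if $\|[r_{i,j}]\|\ge(j-i)/2$ whenever $k-\ell\le i\le k\le j\le k+\ell$.
\end{itemize}

Fix $a\in\LL\setminus\{0\}$ and a shortest word with sum $a$, and let $n_a=10\|a\|$. To \emph{open} $r$ at a regular index $k$ means to insert that word at $k$, and then to erase loops chronologically inside the block $r_{k-n_a,k+n_a}$. By regularity, the insertion creates no intersection in $r_{k-\ell,k+\ell}$ outside this block. So if $r_{k-\ell,k+\ell}$ is self-avoiding, it is still self-avoiding after opening.

\begin{defn}
A defect $\dd$ consists of a configuration $\Gamma$, a black vertex $v$ of one of its contours, and a cyclic word $r$ of length at least $2\sqrt N$, subject to three conditions. The index $0$ is regular for $r$. The word $r_{-\ell,\ell}$ is self-avoiding. The contour of $v$ is $r$ opened at $0$, the modified block starting at $v$.
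\end{defn}

There are boundedly many defects with given $\Gamma$ and $v$. With the path weight $W$ of Appendix B, the weight of a defect is
\[
\rho(\dd):=\frac{W(r_{-\ell,\ell})}{W(r_{-\ell,\ell}\text{ opened at }0)} .
\]
We attach to $\dd$ the periodic sequence of positions given by $z_{-n_a}=v$ and $z_{j+1}-z_j=r_j+a1_{j\equiv0}$.

Let $k=k(\dd)$ be the first positive regular index of $r$. Suppose that $k\le\ell$, and that opening $r$ at $k$ instead of $0$, with the rest of $\Gamma$ left in place, produces a defect. We call this defect $S\dd$ and its configuration $\Gamma'$. The map $S$ is injective. It subtracts $a$ from $z_1,\dots,z_k$ and then shifts the indices by $k$. Set
\[
D(\dd):=[r_{0,k}],\qquad \Delta M(\dd):=\mu_{\Gamma'}(M_v)-\mu_\Gamma(M_v),
\]
where $M_v$ is the sum of the $\sigma_i$ over the ball $B_v$ of radius $10\ell$ around $v$.

The vertex $v$, and any defect based at $v$, is \emph{good} if the arc from $v-10\ell$ to $v+10\ell$ contains no wasteful arc of length at least $\ell/2$ and no black vertex with $\sep\le100n_a$. A defect is \emph{mobile} if $S\dd$ is defined and at least one of $\dd$, $S\dd$ is good. Sums $\sum_\dd$ run over the mobile defects of $\Gamma$. For a function $F$ of defects, $\widehat F(v)$ is the sum of $\rho F$ over the mobile defects based at $v$.

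Finally, let $U_v$ be the ball of radius $R$ centred at distance $2R$ from $v$ in a fixed direction. Let $u^R(v)$ be the average of $u_N(i/N)$ over $i\in U_v$. The mean $\lambda$ of $u_N$ is not controlled by \eqref{prod}, so we introduce
\[
\Lambda_N:=\E\sqrt{1+\lambda^2}\le C\sqrt N,\qquad g^*:=\Lambda_N^{-1}\sqrt{1+\lambda^2}\,g,
\]
and write $\E^*$ for integration against $g^*d\mu\,dt$.

\begin{prop}[Conservation law]\label{conslaw}
Let $\vartheta=1$ or $\vartheta=\tanh$. Let $\Phi$ be a function of the time and the defect with $|\Phi|\le CL$. Then
\[
\E\sum_\dd\rho\Big\{\vartheta(\lambda)\big(\Phi(S\dd)-\Phi(\dd)\big)+\frac{\vartheta(\lambda)u^R(v)-\vartheta'(\lambda)}{N}\,\Delta M\,\Phi(S\dd)\Big\}=O(\Lambda_NN^{-1/6}).
\]
Moreover $c\le\rho\le C$ and $|D|+|\Delta M|\le Ck$.
\end{prop}

The one-block estimate is needed with weights. For $0\le\alpha\le1/10$ and $v$ on a contour $\gamma$, let
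\[
w_\alpha(v):=\frac1N\sum_{v'\in\gamma\text{ black}}\Big(\frac{|v-v'|^2+R^2}{N^2}\Big)^{-\alpha/2},\qquad Z_\alpha:=\E\frac1N\sum_vw_\alpha(v),
\]
and define the measure $\PP_N[\,\cdot\,]:=(1+Z_\alpha)^{-1}\E\frac1N\sum_vw_\alpha(v)\,[\,\cdot\,]$. Note that $w_0=L$. On long contours $cN^{-1/2}\le w_\alpha\le CN^\alpha$ and $w_\alpha(v+1)=w_\alpha(v)(1+O(1/R))$.

Let $\bar s_n(v)$ be the mean of the $n$ letters after $v$, and $p_n=\nabla\tau(\bar s_n)$, with $\nabla\tau(0):=0$.

\begin{prop}[One-block estimate]\label{oneblock}
Fix $\alpha$. Every sequence $N\to\infty$ has a subsequence along which, for all $a$ and for each of the pairs
\[
(F,\bar F)=(k,1),\qquad(D,\bar s_n),\qquad(\Delta M,-2m_*\,a\wedge\bar s_n),
\]
we have
\[
\lim_{n,n'\to\infty}\limsup_{N\to\infty}\PP_N\Big[\Big|\frac1{n'}\sum_{0\le j<n'}\widehat F(v+j)-e^{p_n\cdot a}\bar F\Big|^2+1_{\|\bar s_n\|<1/2}\Big]=0 .
\]
All moments of $\widehat{k^2}$ under $\PP_N$ are bounded in $N$. The same statements hold with $\E^*$ in place of $\E$.
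\end{prop}

\subsection{Derivation of the Gibbs--Thomson law}

\begin{proof}[Proof of Theorem \ref{GT}]
Fix a small $\alpha>0$, depending only on $\tau$. We work along a subsequence for which Proposition \ref{oneblock} holds with this $\alpha$ and with $\alpha=0$. By Lemma \ref{bath} below, $\E\|\nabla u_N\|_2^2\le C$.

\medskip\noindent\textbf{Step 1}: \emph{Contours do not concentrate.} Functions in $H^1$ are unbounded, so we need a trace inequality on contours. For a long contour $\gamma$ let $\nu_\gamma=\frac1N\sum_{v\in\gamma}\delta_{v/N}$ and $I_\gamma=\frac1N\sum_{v\in\gamma}w_\alpha(v)$. A disc of radius $\varrho\ge R/N$ has $\nu_\gamma$-measure at most $C\varrho^{\alpha/2}I_\gamma^{1/2}$.

Let $u_{N,\eta}$ be the average of $u_N-\lambda$ over discs of radius $\eta$. By Poincar\'e's inequality, the averages of $u_N$ over two nearby balls of radii comparable to $\varrho$ differ by at most $C$ times the $L^2$ norm of $\nabla u_N$ on a disc of radius $C\varrho$. Integrating against $\nu_\gamma$ and summing over dyadic $\varrho$ gives
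\[
\|u^R-\lambda-u_{N,\eta}\|_{L^2(\nu_\gamma)}\le C\eta^{\alpha/4}I_\gamma^{1/4}\|\nabla u_N\|_2 .
\]
By H\"older's inequality and the moment bounds,
\begin{equation}\label{trace}
\E\frac1N\sum_vL\,(1+\widehat k)\,|u^R-\lambda-u_{N,\eta}|\le C\eta^{\alpha/4}Z_\alpha^{1/4}.
\end{equation}
The same holds with $\eta=1$ and $u_{N,\eta}$ replaced by $0$.

We bound $Z_\alpha$ by a virial argument. Let $\mathsf K:\T\to\R^2$ equal $z(|z|^2+R^2/N^2)^{-\alpha/2}$ near $0$, with a fixed smooth cutoff. For $a\in V$ take
\[
\Phi(\dd)=\frac1N\sum_{j=1}^{|r|}a\cdot\mathsf K\Big(\frac{z_0-z_j}N\Big).
\]
Under $S$ the point $z_0$ moves by $D$, and $k$ of the $z_j$ move by $-a$. Hence
\[
N(\Phi(S\dd)-\Phi(\dd))=a\cdot\mathsf M(v)D+O(w_\alpha\ell^2/R),
\]
where
\[
\mathsf M(v):=\frac1N\sum_{v'\in\gamma}\nabla\mathsf K\Big(\frac{v-v'}N\Big)=w_\alpha(v)(\mathrm{id}+O(\alpha))+O(L).
\]
The matrix $\mathsf M$ changes by $O(w_\alpha/R)$ from $v$ to $v+1$. So Proposition \ref{oneblock} allows us to replace $\widehat D$ by $e^{p_n\cdot a}\bar s_n$, with an error $o(1+Z_\alpha)$.

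The norm $\tau$ is invariant under the reflection exchanging $a$ and $-a$. Therefore $p=\nabla\tau(s)$ satisfies $(p\cdot a)(s\cdot a)\ge0$, and
\[
\sum_{a\in V}e^{p\cdot a}\,a\cdot s=\sum_{a\in V}\sinh(p\cdot a)\,a\cdot s\ge\sum_{a\in V}(p\cdot a)(a\cdot s)=c\,\tau(s).
\]
Sum Proposition \ref{conslaw} over $a\in V$, with $\vartheta=1$. For small $\alpha$ the first term is at least $cZ_\alpha-C$. The second is $O(\Lambda_N+Z_\alpha^{1/4})$, by \eqref{trace} and the moment bound under $\E^*$. Thus
\begin{equation}\label{Z}
Z_\alpha\le C\Lambda_N .
\end{equation}

\noindent\textbf{Step 2}: \emph{Balance of forces.} Let $\Psi(t,\chi,\pi,L,\gamma)$ be bounded and Lipschitz, and vanish for small $L$. Extend it with these properties to all continuous curves. For $\psi\in C_c^\infty(\R)$ let
\[
\Psi_\psi:=\int\psi(s)\,\Psi(t,\chi,\pi,L,\gamma(s+\cdot))\,ds .
\]
Define $\Phi(\dd)$ by evaluating $\Psi_\psi$ with the marked contour replaced by the curve $j/N\mapsto z_j/N$, of period $|r|/N$, both in the last two arguments and inside $\pi_N$.

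Apart from the shift of indices, $S$ changes this curve by $O(\ell/N^2)$ in the metric \eqref{metric}. It changes $\chi_N$ by the same amount in $L^1$. Therefore
\[
N(\Phi(S\dd)-\Phi(\dd))=-k\,\Psi_{\psi'}+O(\ell^2/N),
\]
where $\Psi_{\psi'}$ is evaluated at $(t,\chi_N,\pi_N)$ and the contour read from $v$. Combining the two propositions with \eqref{trace} and \eqref{Z}, we obtain for $Q(p)=e^{p\cdot a}$
\begin{equation}\label{balance}
\E\frac1N\sum_v\Big\{\vartheta\,Q(p_n)\Psi_{\psi'}+2m_*\big(\vartheta\,(\lambda+u_{N,\eta})-\vartheta'\big)\,\nabla Q(p_n)\wedge\bar s_n\,\Psi_\psi\Big\}=o(\Lambda_N).
\end{equation}
Here $\vartheta,\vartheta'$ are evaluated at $\lambda$, and the limits are $N\to\infty$, then $n\to\infty$, then $\eta\to0$. The term containing $\lambda$ uses the one-block estimate under $\E^*$.

Equation \eqref{balance} is linear in $Q$ and is trivial for constant $Q$. By \eqref{trace} and \eqref{Z}, its left side is $O(\Lambda_N\|Q\|_{C^1})$. The exponentials $e^{p\cdot a}$, $a\in\LL$, span a dense subspace of $C^1$ on any ball. So \eqref{balance} holds for $Q(p)=b\cdot p$, for every $b\in\R^2$.

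\medskip\noindent\textbf{Step 3}: \emph{$\Lambda_N$ is bounded.} Suppose that $\Lambda_N\to\infty$ along a subsequence. Take $\vartheta=\tanh$ and $Q(p)=b\cdot p$, and divide \eqref{balance} by $\Lambda_N$. We have $\lambda\vartheta-\vartheta'=\sqrt{1+\lambda^2}+O(1)$, and the term with $u_{N,\eta}$ is $O(\Lambda_N^{1/4})$. What remains is
\[
\E^*\frac1N\sum_vb\wedge\bar s_n\,\Psi_\psi=o(1).
\]
Summation by parts replaces $\bar s_n$ by the chord $D_\eta:=(\gamma(\eta)-\gamma(0))/\eta$, with an error $O(\eta)$. Hence any limit $\Q^*$ of the laws of $(t,\chi_N,\pi_N)$ under $\E^*$ satisfies $\Q^*\int b\wedge\gamma'(0)\,\Psi_\psi\,d\pi=0$.

Since $b$, $\psi$ and $\Psi$ are arbitrary, all curves of $\pi$ are constant. By \eqref{stokes}, $\chi$ is then identically $0$ or $1$. But $m_*\int(2\chi-1)=m$ by Lemma \ref{apriori}, and $|m|<m_*$. This is a contradiction.

\medskip\noindent\textbf{Step 4}: \emph{Two-block estimate.} Let $a\in V$, $Q_n=e^{p_n\cdot a}$ and $n_1\le\eta N$. Take
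\[
\Phi(\dd)=\frac{|r|}{Nn_1}\sum_{0\le j<n_1}Q_n(\theta^jr).
\]
The force term in Proposition \ref{conslaw} is now known to be bounded, so
\[
\E\frac1N\sum_\dd\rho\,\frac{|r|}N\sum_{0\le i<k}\big(Q_n(\theta^{n_1+i}r)-Q_n(\theta^ir)\big)=O(\eta).
\]
Contours with $L\le2\eta$ contribute $O(\eta)$. On the others, the inner sum may be replaced by $k\,(Q_n(v+n_1)-Q_n(v))$. Indeed, the windows involved differ by $O(k)$ letters, and $\nabla\tau$ is Lipschitz away from $0$. Proposition \ref{oneblock} with $1\ll n'\ll n$ then replaces $\widehat k$ by $Q_n(v)$. On a closed contour,
\[
\sum_vQ_n(v)\big(Q_n(v+n_1)-Q_n(v)\big)=-\frac12\sum_v\big(Q_n(v+n_1)-Q_n(v)\big)^2 .
\]
Using all $a\in V$, we conclude that
\[
\limsup_{n\to\infty}\limsup_{N\to\infty}\sup_{n_1\le\eta N}\E\frac1N\sum_vL\,|p_n(v+n_1)-p_n(v)|^2\le C\eta .
\]
The direction of $s$ is a continuous function of $\nabla\tau(s)$. So most of the vectors $\bar s_n(v+j)$, $j\le\eta N$, have nearly the same direction, and they have norm at least $1/2$. Their average is $D_\eta+o(1)$. Outside a set whose measure tends to zero with $\eta$, we therefore have $\|D_\eta\|\ge1/4$, and $p_n$ is close to $\nabla\tau(D_\eta)$.

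\medskip\noindent\textbf{Step 5}: \emph{Conclusion.} Along a further subsequence, $(t,\chi_N,\pi_N,u_N-\lambda)$ converges in law, the last component in $L^2(\T)$. Let $\bar u$ be the conditional mean of the last component of the limit, given the others. By Step 3 we may also assume that the images of the signed measures $\E[\lambda\,\cdot\,]$ converge to some $\Q^\lambda$. Set
\[
u:=\bar u+d\Q^\lambda/d\Q,
\]
using the absolutely continuous part of $\Q^\lambda$. Statement (i) follows from lower semicontinuity and Jensen's inequality.

By Step 4, $\|\gamma'\|\ge1/4$ almost everywhere on the curves of $\pi$. By \eqref{trace}, the disc averages of $\bar u$ converge along these curves, in $L^1(L\,d\pi\,d\Q)$. Denote their limit by $\bar u(\gamma)$. With Step 4, equation \eqref{balance} for $\vartheta=1$ becomes
\begin{multline*}
\Q\int\Big\{b\cdot\nabla\tau(\gamma'(0))\Psi_{\psi'}+2m_*\bar u(\gamma(0))\,b\wedge\gamma'(0)\,\Psi_\psi\Big\}d\pi\\
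+2m_*\Q^\lambda\int b\wedge\gamma'(0)\,\Psi_\psi\,d\pi=0 .
\end{multline*}
Since $\pi$ is shift invariant, the convolutions can be moved off $\Psi$. The identity then says that a certain finite signed measure vanishes. Restrict it to a set of full $\Q$-measure that is null for the singular part of $\Q^\lambda$, and let $b$ and $\psi$ range over countable dense sets. We find that, $\Q$-almost surely, each curve satisfies
\[
\big(\nabla\tau(\gamma')\big)'=-2m_*\,u(\gamma)\,|\gamma'|\,\mathrm n
\]
in the sense of distributions. So the unit tangent is absolutely continuous, $u(\gamma)$ is the usual trace, and $\kappa_\tau=2m_*u$.

On a short arc that is a Lipschitz graph, the trace of $u$ has $L^2$ norm at most $C\|u\|_{H^1}$. By a continuity argument, in arclength,
\begin{equation}\label{holder}
|\mathrm t(s)-\mathrm t(s')|\le C\|u\|_{H^1}|s-s'|^{1/2}\qquad\text{for }|s-s'|\le c(1+\|u\|_{H^1})^{-2}.
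\end{equation}
The curves are thus of class $H^2$ and their lengths are bounded below, so there are finitely many.
\end{proof}

\subsection{Auxiliary result: Elimination of the continuous spins}

A site is \emph{active} if it lies within distance $\log^2N$ of a contour of length at least $\log^2N$. Let $\langle\cdot\rangle$ denote integration against $d\mu\,dt$. Put
\[
g^\vartheta=\vartheta(\lambda)g,\qquad h_v=N^{-1}\big(\vartheta(\lambda)u^R(v)-\vartheta'(\lambda)\big)g,
\]
and
\[
\mathcal D=\sum_i\big\langle\act(\nabla_i\sqrt g)^2\big\rangle,\qquad
\mathcal D_1=\sum_{v,i}\big\langle\act\big(|\nabla_i(g^\vartheta-\sigma_ih_v)|+|\nabla_ih_v|\big)\big\rangle .
\]
The last sum is over all black vertices $v$ and sites $i$ with $\|i-v\|\le\log^2N$. Define $\mathcal D^*$ like $\mathcal D$, with $g^*$ in place of $g$. The next lemma says that near the contours, $\sigma$ behaves like an Ising model in the field $u_N/N$.

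\begin{lem}\label{bath}
We have $\mathcal F(f_{t_0})+\E[1_{t\le t_0}\|\nabla u_N\|_2^2]\le\mathcal F(f_0)$ for all $t_0\le T$. Moreover,
\[
\mathcal D\le\Lambda_NN^{-1/2+\eps},\qquad\mathcal D+\mathcal D^*\le N^\eps,\qquad\mathcal D_1\le\Lambda_NN^{-1/5+\eps}.
\]
\end{lem}

\begin{proof}
Let $y=x-\sigma$, and let $E$ be the conditional expectation given $\sigma$ at time $t$. For a vector $e$ with zero sum, Gaussian integration by parts gives
\begin{equation}\label{ibp}
E[(e\cdot y)\,\Xi-\partial_e\Xi]=E[\Xi\,\partial_e\log f].
\end{equation}
Let $I=E\langle A\nabla_x\log f,\nabla_x\log f\rangle$. By \eqref{prod}, $\E I\le C_0N^{-2}$. Taking $\Xi=1$ and $e=\delta_i-\delta_j$ yields $\|\nabla u_N\|_2^2\le N^2I$, and hence the first claim.

Fix $v$ and $i$ as in $\mathcal D_1$. Let $\bar y$ be the average of $y$ over $U=U_v$, a set that does not contain $i$. Let $I_v$ be the part of $I$ coming from bonds within distance $4R$ of $v$, and let
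\[
\varkappa=(1+|\lambda|)/N+\sqrt{I\log N}.
\]
Effective resistances on the torus are $O(\log N)$. So if $e$ is a difference of two probability vectors, $E(\partial_e\log f)^2\le C\varkappa^2$. If both are supported in $U\cup\{i\}$, it is also at most $CRI_v$.

Let $\mathsf g$ be the standard Gaussian measure. For a bounded function $F$ of $y_i$, let $\tilde F$ be the bounded solution of $y\tilde F-\tilde F'=F-\mathsf g(F)$. It has a bounded derivative, and $\mathsf g(\tilde F)=\mathsf g(yF)$. Let $\mathbf u$ and $\mathbf u_U$ be the uniform probability vectors on $\LL_N$ and $U$. Apply \eqref{ibp} with $(e,\Xi)$ equal to $(\delta_i-\mathbf u,\tilde F)$, $(\delta_i-\mathbf u_U,\tilde F)$, $(\delta_i-\mathbf u_U,\tilde F\bar y)$ and $(\mathbf u_U-\mathbf u,\tilde F\bar y)$. Since $\mathbf u\cdot y=\lambda/N$, we get in turn
\begin{align*}
EF&=\mathsf g(F)+O(\varkappa),\\
EF&=\mathsf g(F)+E[\tilde F\bar y]+O(\sqrt{RI_v}),\\
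E[F\bar y]&=\mathsf g(F)E\bar y+E[\tilde F\,(\bar y^2-|U|^{-1})]+O(\varkappa\|\bar y\|_2),\\
E[\tilde F\,(\bar y^2-|U|^{-1})]&=O(\varkappa\|\bar y\|_2+\varkappa^2).
\end{align*}
The last line also holds with $1$ in place of $\tilde F$, which gives $\|\bar y\|_2\le C(\varkappa+1/R)$. We may apply the last two lines to $\tilde F$ as well as to $F$. With $\mathrm{err}=\sqrt{RI_v}+\varkappa/R+\varkappa^2$, this yields
\[
EF=\mathsf g(F)+\mathsf g(yF)E\bar y+O(\mathrm{err}),\qquad E[F\bar y]=\mathsf g(F)E\bar y+O(\mathrm{err}).
\]

Choose $F$ so that $F\mathsf g$ is the uniform law on $\{|y_i+\sigma_i|\le1\}$. Let $A_0=gEF$ and $A_1=gE[F\bar y]$. For $\vartheta=1$ we have $h_v=gE\bar y$, so
\[
A_0=g+O(\varkappa g),\qquad A_0=g-\sigma_ih_v+O(g\,\mathrm{err}),\qquad A_1=h_v+O(g\,\mathrm{err}).
\]
On the other hand, $A_0=\int f\,d\mathfrak n$ and $A_1=\int f\bar y\,d\mathfrak n$, where $\mathfrak n$ is a constant multiple of $1_{|x_i|\le1}\prod_{j\ne i}e^{-y_j^2/2}dx$. This measure does not depend on $\sigma_i$, and $\mu(\sigma)\mathfrak n\le Cc_i\mm$. So $J_i=\int(\nabla_i\sqrt f)^2d\mathfrak n$ satisfies $\sum_i\langle J_i\rangle\le CN^{-2}$. By Cauchy--Schwarz,
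\[
|\nabla_i\sqrt{A_0}|\le\sqrt{J_i},\qquad|\nabla_iA_0|+|\nabla_iA_1|\le C\sqrt{J_i}\max_{\sigma,\sigma^i}\,(1+\varkappa)\sqrt g .
\]

An active site is within distance $2\log^2N$ of $\Gamma$ in both $\sigma$ and $\sigma^i$, and each configuration has at most $N^{1+\eps}$ such sites. By Lemma \ref{apriori},
\[
\E\varkappa\le\Lambda_NN^{-1+\eps},\qquad\E\varkappa^2\le C\Lambda_NN^{-3/2},\qquad\E\sum_{\text{all }v}I_v\le CR^2N^{-2}.
\]
It follows that $\mathcal D\le CN^{-2}+N^{1+\eps}\E\varkappa^2$, and that
\[
\mathcal D_1\le N^\eps\big(R^{3/2}N^{-1/2}+\Lambda_N/R+\Lambda_NN^{-1/2}\big).
\]
These are the stated bounds for $\vartheta=1$.

Finally, $\nabla_i\lambda=-\nabla_i\sigma_i/N$. So for $\vartheta=\tanh$ the term $\vartheta'$ in $h_v$ cancels the first-order variation of $\vartheta(\lambda)$. The additional errors are $O((|g\,u^R|/N+|\nabla_ig|+g/N)/N)$, which is negligible. Also $(\nabla_i\sqrt{g^*})^2\le C\Lambda_N^{-1}(\sqrt N(\nabla_i\sqrt g)^2+N^{-2}g)$, which bounds $\mathcal D^*$.
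\end{proof}

\subsection{Auxiliary result: Peierls estimates out of equilibrium}

\begin{lem}\label{peierls}
The following hold, and so do their analogues for $\E^*$ and $\mathcal D^*$.

(i) For $n\le20\ell$,
\[
\PP_N[\text{the arc from $v$ to $v+n$ is wasteful}]\le C(c_0\xi^{1/10})^n+N^{\alpha-1+\eps}\mathcal D .
\]

(ii) The sum $\mathcal S:=\sum_v(c_0\xi)^{2\sep(v)}$ satisfies $\E\mathcal S\le N^\eps\mathcal D+CN^{-1}$.
\end{lem}

The proof combines the Peierls map with canonical paths that have almost no energy barrier. Sets of edges are added modulo $2$.

\begin{lem}\label{paths}
Let $\omega,\omega'$ be walks with the same endpoints, and let $n=\max(|\omega|,|\omega'|)\le20\ell$. Let $\sigma\mapsto\sigma'$ be the local modification with $\partial\sigma'=\partial\sigma+\omega+\omega'$, and let $b(\sigma)=|\partial\sigma+\omega|+n-|\partial\sigma|$. Then, for $q=1,2$ and any $\phi$,
\[
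\sum_\sigma\mu(\sigma)\xi^{b(\sigma)}|\phi(\sigma')-\phi(\sigma)|^q\le C\ell^4\sum_i\mu\big[\act|\nabla_i\phi|^q\big].
\]
Here $\sigma$ ranges over configurations with a contour of length at least $\sqrt N/2$ within distance $100\ell$ of $\omega$, and $i$ ranges over sites within distance $n+C$ of the start of $\omega$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{peierls}]
In both parts we use $g(\sigma)\le2g(\sigma')+2(\sqrt{g(\sigma')}-\sqrt{g(\sigma)})^2$. For fixed $\omega,\omega'$, the map $\sigma\mapsto\sigma'$ is injective.

(i) Let $\omega$ be the wasteful arc, on the contour $\gamma$, and let $\omega'$ be a geodesic with the same endpoints. Then $\mu(\sigma)\le\xi^{n/10}\mu(\sigma')$ and $b=0$.

Removing the edges of $\omega$ and $\omega'$ from $\gamma$ leaves at most $Cn$ arcs. Each lies in a contour of $\sigma'$ passing within distance $n$ of $v$. The removed edges and the arcs of length at most $\ell$ contribute $O(\ell^2N^{\alpha-1})$ to $w_\alpha(v)$, which is negligible. So $w_\alpha(v)\le C\sum w_\alpha(v')$, where the right side is computed in $\sigma'$ and the sum is over vertices of large contours within distance $Cn$ of $v$.

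Now sum over $v$ and over the $6^n$ words $\omega$. Contours that are large but not long contribute $o(1)$ to $\frac1N\sum w_\alpha(v')$. This gives the first term of the bound, and Lemma \ref{paths} gives the second.

(ii) Suppose that $\sep(v)=d\le\ell/100$, attained at $v'$. Four edge-disjoint arcs of $\Gamma$ of length $n=\lfloor\ell/2\rfloor$ start from $v$ or $v'$. Their endpoints lie in the ball of radius $n+d+C$ around $v$.

Among four points of the unit ball of $\|\cdot\|$, two are within distance $3/2$. Indeed, the unit sphere has length $6$, so this holds for their radial projections. By convexity, the distance between two points of the ball is at most the maximum of $1$ and the distance between their projections.

Let $\omega$ consist of the two corresponding arcs, joined if necessary by a geodesic from $v$ to $v'$. Let $\omega'$ be a geodesic between the endpoints of $\omega$. Then $b\le2d$, and
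\[
|\partial\sigma'|-|\partial\sigma|\le-2n+d+\tfrac32(n+d)+C\le-\ell/5 .
\]
There are at most $c_0^\ell$ choices of $\omega$ for each $v$. Hence
\[
\E\,\#\{v:\sep(v)=d\}\le N^\eps\big(N^2\xi^{\ell/5}+\xi^{-2d}\mathcal D\big).
\]
Multiply by $(c_0\xi)^{2d}\le N^\eps\xi^{2d}$ and sum over $d$. Vertices with $\sep>\ell/100$ contribute $O(N^2(c_0\xi)^{\ell/50})$. For large $K$ this proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{paths}]
After adding an edge at either end of both walks, we may regard them as words. Two letters at an angle of at least $120^\circ$ have their sum in $V\cup\{0\}$. By transposing neighbouring letters and contracting such pairs, any word can be reduced to an ordered geodesic word that depends only on its sum. This takes $O(n^2)$ operations and never increases the length.

So $\omega$ is connected to $\omega'$ through walks $\omega''$ of length at most $n+C$, and $|\partial\sigma+\omega+\omega''|\le|\partial\sigma|+b+C$. Each operation is realized by boundedly many spin flips. We obtain a sequence of $O(n^2)$ flips, independent of $\sigma$, along which the weight stays above $c\,\mu(\sigma)\xi^{b(\sigma)}$.

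The flipped sites are active, because the nearby contour has diameter at least $cN^{1/4}$ and is only altered within distance $C\ell$. Telescope along the sequence.
\end{proof}

\subsection{Auxiliary result: Detailed balance for the large contours}

A \emph{move at $v$} is a pair $(\Gamma,\Gamma')$ in which $\Gamma'$ is obtained by replacing an arc of a long contour, starting at $v$, by another arc with the same endpoints. Both arcs must have length at most $2\ell$. We write $\bar\phi(\Gamma)=\mu_\Gamma\phi$ and $\Delta M=\bar M_v(\Gamma')-\bar M_v(\Gamma)$. The symbol $\sum^{\mathrm{mv}}$ is the time integral of the sum over all moves, with weights $\min(\mu(\Gamma),\mu(\Gamma'))$.

\begin{lem}\label{db}
We have
\[
\textstyle\sum^{\mathrm{mv}}\big|\bar g^\vartheta(\Gamma')-\bar g^\vartheta(\Gamma)-\Delta M\,\bar h_v(\Gamma)\big|\le N^\eps\mathcal D_1+CN^{-1}.
\]
Also $\sum^{\mathrm{mv}}|\bar g(\Gamma')-\bar g(\Gamma)|\le N^{1/2+\eps}$, and likewise for $g^*$.
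\end{lem}

\begin{proof}
We first show that for any family $\phi_v$, indexed by all black vertices,
\begin{equation}\label{mv}
{\textstyle\sum^{\mathrm{mv}}}|\bar\phi_v(\Gamma')-\bar\phi_v(\Gamma)|\le N^\eps\sum_v\sum_{i\in B_v}\langle\act|\nabla_i\phi_v|\rangle+N^{-9}\sum_v\langle|\phi_v|\rangle .
\end{equation}
Fix $v$ and the two arcs, for which there are $N^\eps$ choices. Let $\mathcal A$ be the event that no small contour meets either arc. By \eqref{cluster} it has probability at least $c_0^{-\ell}$ under both $\mu_\Gamma$ and $\mu_{\Gamma'}$.

Given $\mathcal A$, the small contours have the same law under the two measures. So the difference of the two conditional means of $\phi_v$ is controlled by Lemma \ref{paths}, in which $\mu(\sigma)\xi^{b}=\min(\mu(\sigma),\mu(\sigma'))$.

Removing the conditioning changes the mean by $\cov(\phi_v,1_{\mathcal A})/\mu_\Gamma(\mathcal A)$, and similarly for $\Gamma'$. Apply Proposition \ref{covprop}. Loops within distance $\ell$ of the arcs are treated by Lemma \ref{paths}, with $\omega$ trivial and $\omega'=\gamma$, so that $b=|\gamma|$. The other loops carry a factor $(c_0\xi)^\ell$, and
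\[
\sum_\gamma\xi^{|\gamma|}\mu_\Gamma|\nabla_\gamma\phi_v|\le CN^2\mu_\Gamma|\phi_v| .
\]
This proves \eqref{mv}. Taking $\phi_v=g$, the second claim follows from Cauchy--Schwarz and $\mathcal D\le N^\eps$.

For the first claim, apply \eqref{mv} to $h_v$ and to $g^\vartheta-M_vh_v$. For $i\in B_v$,
\[
|\nabla_i(g^\vartheta-M_vh_v)|\le|\nabla_i(g^\vartheta-\sigma_ih_v)|+C\ell^2|\nabla_ih_v| .
\]
It remains to replace the mean of $M_vh_v$ by $\bar M_v\bar h_v$. The error is $\cov(h_v,M_v)$. Proposition \ref{covprop} and Lemma \ref{paths} bound it as above, in terms of $\nabla_ih_v$ with $\|i-v\|\le20\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{conslaw}}

\noindent\textbf{Step 1}: \emph{Bounds.} In the expansion \eqref{cluster} of $\log\rho$, all clusters cancel by translation, except those that meet the block or both halves of the word. Since $0$ is regular, these have a bounded sum. So $c\le\rho\le C$.

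Under $S$ an arc of length $O(k)$ moves by a bounded distance. By \eqref{mag}, $|\Delta M|\le Ck$.

\medskip\noindent\textbf{Step 2}: \emph{$S$ and $S^{-1}$ are defined on good defects.} We use the following fact.
\begin{equation}\label{vitali}
\parbox{0.82\textwidth}{If the indices $1,\dots,n$ are all irregular, they lie in an interval $[i,j]\subset[1-\ell,n+\ell]$ with $\|[r_{i,j}]\|\le\frac56(j-i)$.}
\end{equation}
To see this, cover them by intervals that violate regularity. These have length at least $2$. A minimal subcover of their union splits into two disjoint families, one of which covers a third of its length. Each interval of that family loses half of its length, and \eqref{vitali} follows.

Let $\dd$ be good. The word $r$ differs from the contour by boundedly many letters, so \eqref{vitali} gives $k\le\ell$. Every subword of $r$ of length $2\ell/3$ is self-avoiding, since it lies in $r_{-\ell,\ell}$ or in the contour. Longer subwords near $0$ cannot close up, as they would yield a wasteful arc. So $r_{k-\ell,k+\ell}$ is self-avoiding, and $r$ opened at $k$ has no loop shorter than $2\ell/3$.

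A longer loop, or a collision with another contour, would yield either a wasteful arc or a vertex with $\sep\le100n_a$. Hence $S\dd$ is a defect. The argument for $S^{-1}$ is symmetric.

\medskip\noindent\textbf{Step 3}: \emph{$S$ almost preserves the weight $\mu(\Gamma)\rho$.} Let $\dd$ be mobile. Let $\omega$ and $\omega'$ be the word $r_{-3\ell,3\ell}$ opened at $0$ and at $k$. By \eqref{cluster} and the absence of long wasteful arcs,
\[
\rho(\dd)=\frac{W(r_{-3\ell,3\ell})}{W(\omega)}\,e^{O(N^{-3})},\qquad\rho(S\dd)=\frac{W(r_{-3\ell,3\ell})}{W(\omega')}\,e^{O(N^{-3})},
\]
because only clusters of size at least $c\ell$, with $c$ absolute, notice the enlargement of the window.

Similarly, by \eqref{marg}, $\mu(\Gamma')/\mu(\Gamma)$ equals $W(\omega')/W(\omega)$ up to two kinds of clusters. The first have size greater than $\ell$. The second meet both the moving arc and the part of $\Gamma$ outside $\omega$, and such a cluster near $v+j$ has size at least $2\sep(v+j)-C$. Their total contribution is in any case at most $c_0\ell+C$. Therefore
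\begin{equation}\label{invar}
\Big|\frac{\mu(\Gamma)\rho(\dd)}{\mu(\Gamma')\rho(S\dd)}-1\Big|\le N^\eps\Big(N^{-3}+\sum_{|j|\le3\ell}(c_0\xi)^{2\sep(v+j)}\Big),
\end{equation}
where $\sep$ may be computed in $\Gamma'$. We also get $\mu(\Gamma)\le N^\eps\mu(\Gamma')$.

\medskip\noindent\textbf{Step 4}: \emph{Summation.} Consider the time integral of
\[
\sum_{\dd\text{ mobile}}\Big(\mu(\Gamma')\rho(S\dd)\,\bar g^\vartheta(\Gamma')\,\Phi(S\dd)-\mu(\Gamma)\rho(\dd)\,\bar g^\vartheta(\Gamma)\,\Phi(\dd)\Big),
\]
the sum now being over all $\Gamma$. By Step 2 and injectivity, each good defect occurs exactly once with each sign. By Lemma \ref{peierls} with $\alpha=0$, the other defects contribute at most $N^\eps(\mathcal D+N^{-1})$.

By \eqref{invar} and Lemma \ref{peierls}(ii), replacing $\mu(\Gamma')\rho(S\dd)$ with $\mu(\Gamma)\rho(\dd)$ costs the same amount. By Lemma \ref{db}, we may then replace $\bar g^\vartheta(\Gamma')$ with $\bar g^\vartheta(\Gamma)+\Delta M\,\bar h_v(\Gamma)$. The resulting expression is the left side of the proposition. By Lemma \ref{bath} the total error is at most $\Lambda_NN^{-1/5+\eps}$. \qed

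\subsection{Proof of Proposition \ref{oneblock}}

The argument is the same for $\E$ and $\E^*$. We use the terminology of Appendix A.

By \eqref{vitali}, a defect with $k\ge n\ge C$ forces a wasteful arc of some length $n'\in[n-C,4\ell]$, starting within $n'+C$ letters of $v$. Since $k\le\ell$, Lemma \ref{peierls}(i) gives the moment bounds.

Along a subsequence, the law under $\PP_N$ of the word read from $v$ converges to a finite measure $\mathsf P$ on $V^{\mathbb Z}$. It is shift invariant, because $w_\alpha$ varies slowly. By Lemma \ref{peierls}(i), a given arc of length $n$ is wasteful with $\mathsf P$-measure at most $Ce^{-n}$. So almost every word is tame and, by \eqref{vitali}, has regular indices.

Lemma \ref{peierls} also gives the following, outside a set whose $\PP_N$-measure is arbitrarily small for large $N$. The vertex $v$ is good. The part of $\Gamma$ within any fixed distance of $v$ lies on an arc of bounded length. Regularity of the first few indices, and self-avoidance after a fixed rewriting, are decided by boundedly many letters.

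By \eqref{cluster} and \eqref{mag}, the function $\widehat F$ is therefore approximated in measure by local functions of the word, uniformly in $N$. The same is true of the ratio $\mu(\Gamma')/\mu(\Gamma)$ for a fixed move. Both converge in law, jointly with the word, to their infinite-volume versions.

A fixed move changes $w_\alpha$ by a factor $1+o(1)$, and contours of length close to $\sqrt N$ have negligible weight. So the second part of Lemma \ref{db}, multiplied by $N^{\alpha-1}$, shows that $\mathsf P$ satisfies \eqref{dlr} for rewritings of displacement zero. Ergodic components are determined by forward averages, which rewritings preserve. Hence almost every component satisfies the assumptions of Theorem \ref{ens}.

By the ergodic theorem, it remains to compute the mean of $\widehat F$ for an ergodic $\mathsf P$ with mean letter $\bar s$. Opening is a rewriting of displacement $a$, and $\rho$ is the inverse of its weight ratio. So Theorem \ref{ens} gives
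\[
\mathsf P[\widehat F]=e^{\nabla\tau(\bar s)\cdot a}\;\mathsf P[F;\ 0\text{ is regular}].
\]
By Kac's formula, the last factor is $1$ for $F=k$ and $\bar s$ for $F=D$.

For $F=\Delta M$, sum over the successive regular indices from $0$ to $n$. The sum telescopes to the change in total magnetization when the opening moves from $0$ to $n$. Let $m_i$ be the magnetization profile \eqref{mag} of the unopened path, and fix $\delta>0$. Consider the strip, perpendicular to $\bar s$, between $\delta n\bar s$ and $(1-\delta)n\bar s$. Sites outside it contribute $O(\delta n)$. At a site $i$ inside it the change is $m_i-m_{i-a}$, up to errors with sum $o(1)$.

At distance more than $\delta n$ from the line $\R\bar s$, the profile is exponentially close to $m_*$ on the left and to $-m_*$ on the right. So the sum over the strip telescopes to $-2m_*n\,a\wedge\bar s+O(\delta n)$. Dividing by $n$ gives $\mathsf P[\Delta M;\,0\text{ is regular}]=-2m_*\,a\wedge\bar s$. \qed

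\section{Proof of the hydrodynamic limit}

\subsection{Proof of Theorem \ref{main}}

We work along a subsequence given by Theorem \ref{GT}. Write $\zeta=m_*(2\chi-1)$ and $P(\pi)=\sum_j\int\tau(\gamma_j')$. Let $\hat u$ be the conditional mean of $u$ given $(t,\chi)$. The proof uses four lemmas.

\begin{lem}\label{cont}
Along a further subsequence, $(\bar x_t)$ converges in law, uniformly in time on each test function, to a process $\zeta_t=m_*(2\chi_t-1)$. For almost every $t$, $\chi_t$ has law $\Q_t$. The maps $t\mapsto\int\zeta_t\phi$ are absolutely continuous, and the conditional mean of their derivative given $\chi_t$ is $-\int\nabla\hat u\cdot\nabla\phi$. Almost surely, $\hat u$ is harmonic in every disc on which $\chi$ is constant.
\end{lem}

\begin{lem}\label{energy}
For almost every $t$,
\[
\Q_tP(\pi)+\int_0^t\Q_s\|\nabla u\|_2^2\,ds\le\limsup\mathcal F(f_0).
\]
\end{lem}

Next we introduce a relative energy, following [FHLS]. Let $\mathsf d$ be a smooth function that equals the signed distance to $\Sigma_t$ near $\Sigma_t$, is negative in $E_t$, and is positive outside $\overline{E_t}$. Let $\mathrm t^*$ be the unit tangent at the nearest point of $\Sigma_t$. Let $\mathsf p$ be $\nabla\tau(\mathrm t^*)$ multiplied by a cutoff supported in a tubular neighbourhood, with values in $[0,1-c\mathsf d^2]$ and equal to $1-\mathsf d^2$ near $\Sigma_t$. Then $\curl\mathsf p=\kappa_\tau$ on $\Sigma_t$, so the smooth function
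\[
\tilde u:=(\curl\mathsf p-\mathsf d)/(2m_*)
\]
agrees with $u^*$ on $\Sigma_t$. Set $\mathcal E:=P(\pi)-P(E_t)-\int(\zeta-\zeta^*)\tilde u$. By \eqref{stokes},
\begin{equation}\label{coer}
\mathcal E=\sum_j\int_{\gamma_j}\big(\tau(\mathrm t)-\mathsf p\cdot\mathrm t\big)+\int|\chi-1_{E_t}|\,|\mathsf d| .
\end{equation}
The first integrand is at least $c(|\mathrm t-\mathrm t^*|^2+\mathsf d^2)$ near $\Sigma_t$, and at least $c$ elsewhere.

Fix a small $\delta_0$ depending on the solution. We say that $\chi$ is a \emph{graph} at time $t$ if it is the indicator of the set obtained by displacing $\Sigma_t$ normally by some $h\in H^2(\Sigma_t)$ with $\|h\|_{C^1}\le\delta_0$. Finally let
\[
\mathcal R(u):=\int\nabla u\cdot\nabla(\tilde u-u)-\int(\zeta-\zeta^*)\,\partial_t\tilde u .
\]

\begin{lem}\label{reg}
For every $M$ there is $\delta>0$ such that, $\Q$-almost surely, $\|\nabla u\|_2\le M$ and $\mathcal E\le\delta$ imply that $\chi$ is a graph.
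\end{lem}

\begin{lem}\label{graph}
Let $\chi$ be a graph. If $u\in H^1(\T)$ is harmonic off the graph and $2m_*u=\kappa_\tau$ on it, then $\mathcal R(u)\le C\|h\|_{H^1}^2$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{coer}, $E_t$ minimizes $P-\int\zeta\tilde u$. Hence
\[
\frac d{dt}\Big(P(E_t)-\int\zeta^*\tilde u\Big)=-\int\zeta^*\partial_t\tilde u .
\]
With Lemmas \ref{cont} and \ref{energy} and the assumptions on the initial data, this gives, for almost every $t$,
\[
\Q_t\mathcal E\le\int_0^t\Q_s\mathcal R(u)\,ds .
\]

We always have $\mathcal R(u)\le C-\frac12\|\nabla u\|_2^2$. So $\mathcal R(u)\le0$ unless $\|\nabla u\|_2\le M$, for a fixed $M$. If $\chi$ is not a graph, Lemma \ref{reg} then gives $\mathcal R(u)\le C\mathcal E$.

Suppose that $\chi$ is a graph. By \eqref{stokes}, almost every point of the graph lies on one of the finitely many curves of $\pi$, with the same orientation. So $\mathcal E\ge c\|h\|_{H^1}^2$. Two $H^2$ curves have the same curvature almost everywhere on their intersection. Theorem \ref{GT} therefore gives $2m_*u=\kappa_\tau$ on the graph, and the same follows for $\hat u$. By Jensen's inequality and Lemmas \ref{cont} and \ref{graph},
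\[
\Q[\mathcal R(u)\mid t,\chi]\le\mathcal R(\hat u)\le C\|h\|_{H^1}^2\le C\,\Q[\mathcal E\mid t,\chi].
\]

Gronwall's lemma yields $\Q_t\mathcal E=0$. So $\zeta_t=\zeta_t^*$ for almost every $t$, and by continuity for all $t$. The limit is deterministic, so the whole sequence converges in probability. The convergence of $\chi_N$ follows from Lemma \ref{apriori} and compactness. The initial data are constructed in Section 5.3.
\end{proof}

\subsection{Proof of the lemmas}

\begin{proof}[Proof of Lemma \ref{cont}]
The process $\bar x_t(\phi)$ has a martingale part with quadratic variation $O(1/N)$. Its drift is $e\cdot(x-\sigma)$, where $e=-NA\phi(\cdot/N)$. We have $|e|\le C$ and
\[
(\partial_e\log f)^2\le CN^2\langle A\nabla_x\log f,\nabla_x\log f\rangle .
\]
So \eqref{ibp}, with $\Xi=e\cdot y$, and \eqref{prod} bound the drift in $L^2$ of time and probability. This gives tightness, and weak convergence of the drift to the derivative of the limit.

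Test the drift against a bounded continuous function of $t$ and of finitely many $\bar x_t(\phi_j)$. By Lemma \ref{apriori} we may replace $\bar x_t$ by $m_*(2\chi_N-1)$ in this function. The drift may then be replaced by its conditional mean given $\sigma$, which is $\int u_N\Delta\phi+o(1)\|\nabla u_N\|_2$. Theorem \ref{GT}(i) identifies the limit.

Finally, the derivative of $\int\zeta_t\phi$ vanishes almost everywhere on the level sets $\{\int\zeta_t\phi=\pm m_*\int\phi\}$. These events depend only on $\chi_t$. Taking countably many $\phi$ supported in discs proves the last claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
For small $\eta$ consider the bounded continuous function
\[
P_\eta(\pi)=\int(1-\eta/L)_+\,\eta^{-1}\tau(\gamma(\eta)-\gamma(0))\,d\pi .
\]
Cut each contour longer than $\eta N$ into arcs of $\lfloor\eta N\rfloor$ letters and a remainder. By averaging over the starting points, this can be done so that the arcs $\omega_j$ satisfy $NP_\eta(\pi_N)\le\sum_j\tau([\omega_j])+C$.

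A cluster that meets two arcs has size at least $2\sep(v)-C$, unless it meets them within $\ell$ letters of a cut. So \eqref{marg} and \eqref{cluster} bound $\mu(\Gamma)$ by $e^{C\ell+C\mathcal S}\prod_jW(\omega_j)$, multiplied by the activities of the remaining large contours. The latter sum to at most $C$. The cut points can be chosen in $N^{C/\eta}$ ways. By \eqref{tension},
\[
\mu\big[1_{|\Gamma|\le C_1N}\exp(NP_\eta(\pi_N)-C\mathcal S)\big]\le e^{o(N)} .
\]
The marginal of $\mm$ is at most $\mu$, so $N\mathcal F(f_t)\ge\mu[g\log g]$. The entropy inequality now gives
\[
\mathcal F(f_t)\ge\mu\big[g\,(P_\eta(\pi_N)-C\mathcal S/N)\big]-o(1).
\]
Insert this in the first claim of Lemma \ref{bath}, and integrate against a non-negative continuous function of $t$. Let $N\to\infty$, using Lemma \ref{peierls}(ii) and Theorem \ref{GT}(i). Then let $\eta\to0$, using Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
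Choose a smooth field $B$ with $\int_{E_t}\operatorname{div}B=1$. For small $\delta$, \eqref{coer} gives $\int\chi\operatorname{div}B\ge1/2$. By Theorem \ref{GT} and \eqref{stokes},
\[
2m_*\int\chi\operatorname{div}(uB)=\sum_j\int_{\gamma_j}\nabla\tau(\mathrm t)\cdot(\nabla B)\,\mathrm t=O(1).
\]
This bounds the mean of $u$, so $\|u\|_{H^1}\le C(1+M)$.

By \eqref{holder}, the tangents have a uniform modulus of continuity and the lengths are bounded below. For small $\delta$, \eqref{coer} then forces $|\mathrm t-\mathrm t^*|+|\mathsf d|$ to be uniformly small on all curves. So each curve covers a component of $\Sigma_t$ with positive degree.

Apply \eqref{stokes} to the part of $\mathsf p$ near one component. Since $\chi$ is close to $1_{E_t}$ in $L^1$, the total degree over that component is one. Thus $\chi$ is a graph.
\end{proof}

\begin{proof}[Proof of Lemma \ref{graph}]
Write $\|h\|=\|h\|_{H^1}$. Let $X$ be the $C^1$ diffeomorphism of $\T$ that moves points normally by $h$ times a fixed cutoff. It maps $\Sigma_t$ to the graph, and $\|X-\mathrm{id}\|_{H^1}\le C\|h\|$. Set
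\[
w=u-\tilde u-(u^*-\tilde u)\circ X^{-1}.
\]
On the graph $w=u-\tilde u$, so harmonicity gives $\int\nabla u\cdot\nabla(u-\tilde u)=\int\nabla u\cdot\nabla w$.

We have $u=w+u^*\circ X^{-1}+O(\|h\|)$ in $H^1$, and $u^*$ is Lipschitz. Let $\mathsf V$ be the normal velocity of $\Sigma_t$. Changing variables and using \eqref{MS}, we obtain
\begin{equation}\label{Rg}
\mathcal R(u)=-\|\nabla w\|_2^2+2m_*\int_{\Sigma_t}\mathsf V\,w\circ X-\int(\zeta-\zeta^*)\partial_t\tilde u+O(\|h\|\,\|\nabla w\|_2).
\end{equation}

For $s$ near $t$, let $\mathcal G(s,h)$ be the value of $P-\int\zeta\,\tilde u(s)$ on the graph of $h$ over $\Sigma_t$. It is an integral over $\Sigma_t$ of a smooth function of $s$, the position, $h$ and $h'$. With $\kappa$ the curvature of $\Sigma_t$, the Gibbs--Thomson law gives
\[
\partial_h\mathcal G(t,h)[\phi]=2m_*\int_{\Sigma_t}\phi\;w\circ X\;(1+\kappa h).
\]
Let $h_s^*$ describe $\Sigma_s$. It is a critical point of $\mathcal G(s,\cdot)$ for every $s$. So the functional $h\mapsto\frac d{ds}\mathcal G(s,h+h_s^*)|_{s=t}$ is critical at $h=0$, which means that
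\[
\partial_h\mathcal G(t,h)[\mathsf V]-\int(\zeta-\zeta^*)\partial_t\tilde u=O(\|h\|^2).
\]
The two middle terms of \eqref{Rg} therefore add up to $O(\|h\|^2+\|h\|\,\|w\circ X\|_{L^2(\Sigma_t)})$.

Since $\partial_h\mathcal G(t,h)[1]=O(\|h\|)$, the trace and Poincar\'e inequalities give $\|w\circ X\|_{L^2(\Sigma_t)}\le C(\|\nabla w\|_2+\|h\|)$. Young's inequality concludes the proof.
\end{proof}

\subsection{Construction of the initial data}

Fix a large $n$. Place black vertices along $N\Sigma_0$ at spacing about $n$, and join consecutive ones by self-avoiding paths $\omega_j$ of length at most $Cn$. By \eqref{tension}, the sum of $\prod_jW(\omega_j)$ over all choices is at least $\exp(-N(P(E_0)+o_n(1)))$.

Erasing the short closed subwalks, of total length $e$, leaves a configuration $\Gamma$ with one contour near each component of $N\Sigma_0$. By \eqref{marg} and \eqref{griff}, $\prod_jW(\omega_j)\le C\xi^e\mu(\Gamma)$.

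Every erased subwalk contains a junction of two paths, so there are $O(N/n)$ of them. The sum of $\xi^e$ over the choices leading to a given $\Gamma$ is therefore $\exp(o_n(1)N)$. Hence the set $\mathcal A$ of configurations obtained in this way has
\[
\mu(\mathcal A)\ge\exp(-N(P(E_0)+o_n(1))).
\]
For $\Gamma\in\mathcal A$ we have $\mu_\Gamma\lambda=O(n)$. By \eqref{herbst}, $|\lambda|\le N^{1/4}$ with $\mu_\Gamma$-probability at least $1/2$. So $\mm(\mathcal A)$ obeys the same lower bound. Take $f_0=1_{\mathcal A}/\mm(\mathcal A)$, and let $n\to\infty$ slowly with $N$. \qed

\appendix

\section{Equivalence of ensembles for an infinite contour}

A word $s\in V^{\mathbb Z}$ is \emph{tame} if it is self-avoiding and
\[
\liminf_{i,j\ge0,\ i+j\to\infty}\|[s_{-i,j}]\|/(i+j)>1/2 .
\]
Regular indices are defined as before, with $\ell=\infty$.

A \emph{rewriting} $\varphi$ replaces a specified finite subword $\omega$, at a specified position, by another word $\omega'$, and may then shift the origin. Its domain consists of the tame words containing $\omega$ at that position whose image is tame. Its \emph{displacement} is $[\omega']-[\omega]$.

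The two ends of a tame word separate linearly. So by \eqref{cluster}, the ratio $W(\varphi s)/W(s)$ exists as a limit of ratios for truncated words, and it is multiplicative under composition.

\begin{thm}\label{ens}
Let $\mathsf P$ be an ergodic probability measure on tame words, with mean letter $\bar s$, under which regular indices exist. Assume that
\begin{equation}\label{dlr}
\mathsf P(\varphi B)=e^{\nabla\tau(\bar s)\cdot a}\int_B\frac{W(\varphi s)}{W(s)}\,\mathsf P(ds)
\end{equation}
for all rewritings $\varphi$ of displacement $a=0$ and all $B$ in their domain. Then \eqref{dlr} holds for rewritings of every displacement $a$.
\end{thm}

\begin{proof}
\textbf{Step 1}: \emph{There is an exponential factor.} Fix $a$. Every tame word admits a rewriting of displacement $a$: insert a word and erase loops. On the domain of such a rewriting, define
\[
\mathsf P_a(B)=\int_{\varphi B}\frac{W(\varphi^{-1}s)}{W(s)}\,\mathsf P(ds).
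\]
Two rewritings of displacement $a$ differ locally by one of displacement zero. By assumption the definitions therefore agree. They yield a $\sigma$-finite shift-invariant measure $\mathsf P_a$.

For $\mathsf P_a$-almost every word, the right tail is that of a $\mathsf P$-typical word. So its forward averages of local functions converge to their $\mathsf P$-means. By tameness, its regular indices also have frequency $\mathsf P(0\text{ regular})>0$.

When $0$ is regular we can use an opening, whose weight ratio is bounded. Hence $\mathsf P_a(0\text{ regular})<\infty$, and Fatou's lemma shows that $\mathsf P_a$ is finite. The ergodic theorem now gives $\mathsf P_a=c_a\mathsf P$. Composition of rewritings gives $c_{a+b}=c_ac_b$, and $c_0=1$. So \eqref{dlr} holds with some vector $p$ in place of $\nabla\tau(\bar s)$.

\medskip\noindent\textbf{Step 2}: \emph{$p\cdot\bar s\ge\tau(\bar s)$.} Let $B_M$ be the event that both ends of the word have mean letter $\bar s$ and that, for all $j\in\mathbb Z$, the $j$-th vertex is within distance $M+|j|/10$ of $j\bar s$. Choose $M$ with $\mathsf P(B_M)\ge3/4$.

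On $B_M\cap\theta^{-n}B_M$, delete $\omega=s_{0,n}$, join the past to the future, and erase loops. Only $O(M)$ further letters are affected. By \eqref{cluster} and \eqref{griff}, the weight ratio is at least $c/W(\omega)$. By Step 1,
\[
\mathsf P(B_M\cap\theta^{-n}B_M,\ s_{0,n}=\omega)\le C\,W(\omega)\,e^{p\cdot[\omega]}.
\]
Sum over words with $[\omega]=n\bar s+o(n)$. The left side stays bounded below, and by \eqref{tension} the right side is at most $\exp(n(p\cdot\bar s-\tau(\bar s))+o(n))$.

\medskip\noindent\textbf{Step 3}: \emph{$p\cdot d\le\tau(d)$ for $d\in\LL$ in a small cone around $\bar s$.} Let $\omega$ be self-avoiding, with $[\omega]=nd$ and $|\omega|\le Cn$. Insert it at the origin of $s\in B_M$. For large $n$, the past and the translated future are disjoint.

Keep the part of $\omega$ between its first visit to the future and its last earlier visit to the past. Erase the four superfluous pieces, of total length $e$, and put the origin at the first junction. By \eqref{griff} and \eqref{cluster}, the resulting word $s'$ satisfies
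\[
W(s')/W(s)\ge c\,W(\omega)\,\xi^{-e}.
\]
Given $s'$, the pair $(s,\omega)$ is determined by the erased pieces and the length of the part that was kept. So the sum of $\xi^e$ over these pairs is at most $Cn$. By Step 1,
\[
\mathsf P(B_M)\,e^{np\cdot d}\sum_\omega W(\omega)\le Cn .
\]
Paths longer than $Cn$ have negligible weight, so \eqref{tension} gives $p\cdot d\le\tau(d)$.

\medskip
By Steps 2 and 3, the function $d\mapsto\tau(d)-p\cdot d$ has a local minimum at $\bar s$. Hence $p=\nabla\tau(\bar s)$.
\end{proof}

\section{Some classical facts on contours}

Consider the gas of disjoint loops on the infinite hexagonal lattice, with activities $\xi^{|\gamma|}$. Let $q(X)$ be the probability that no loop meets the vertex set $X$. For a self-avoiding path set $W(\omega)=\xi^{|\omega|}q(\omega)$. Let $q_\ell$ be the analogue of $q$ for the gas of small loops on the torus. Then, for large $N$,
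\begin{equation}\label{marg}
\mu(\Gamma)=Z^{-1}\xi^{|\Gamma|}q_\ell(\Gamma),\qquad1\le Z\le4 .
\end{equation}

\noindent\textbf{Fact I} (Cluster expansion [KP]). For small $\xi$,
\begin{equation}\label{cluster}
-\log q(X)=\sum_{\mathcal C\cap X\ne\emptyset}\varphi(\mathcal C),\qquad\sum_{\mathcal C\ni v,\ |\mathcal C|\ge n}|\varphi(\mathcal C)|\le(c_0\xi)^n .
\end{equation}
A cluster $\mathcal C$ is a connected family of loops, its size $|\mathcal C|$ is their total length, and $\varphi$ is translation invariant. A cluster containing two vertices at distance $d$ has size at least $2d$. The same holds for $q_\ell$, with the same clusters up to size $\ell$.

Changing the sign of the activity of the loops that surround $i$ gives
\begin{equation}\label{mag}
\mu_\Gamma(\sigma_i)=\pm\exp\sum_{\mathcal C\cap\Gamma=\emptyset}\varphi_i(\mathcal C),\qquad\sum_{|\mathcal C|\ge n}|\varphi_i(\mathcal C)|\le(c_0\xi)^n .
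\end{equation}
The sign is that of $\Gamma$ at $i$, and only clusters with a loop around $i$ occur. In infinite volume this formula gives $m_*$ when $\Gamma$ is empty, and it defines the magnetization profile of an infinite path.

\medskip\noindent\textbf{Fact II} (Duality and Griffiths' inequality; see [PV]). The loop gas is the high-temperature expansion of the Ising model on the hexagonal lattice with $\tanh\beta^*=\xi^{1/2}$. Consequently $q$ is decreasing, and
\begin{equation}\label{griff}
q(X\cup X')\ge q(X)\,q(X').
\end{equation}
The sum of $W(\omega)$ over the self-avoiding paths between two vertices is the dual two-point function. The surface tension is the norm $\tau$ such that, for paths from a given black vertex,
\begin{equation}\label{tension}
e^{-\tau(d)-o(|d|)}\le\sum_{[\omega]=d}W(\omega)\le e^{-\tau(d)} .
\end{equation}
It has the symmetries of $\LL$.

\medskip\noindent\textbf{Fact III} (Positive stiffness). Summing out the white spins of the dual model gives a ferromagnetic Ising model on $\LL$ at high temperature. By [CIV, Theorem B], for every finite-range Ising ferromagnet above its critical temperature, the inverse correlation length is the support function of a convex body whose boundary is analytic and has positive curvature. Hence $\tau$ is smooth away from $0$, and $\nabla^2\tau(d)$ is positive on $d^\perp$.

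\bigskip
\noindent\textbf{Bibliography}

\begin{itemize}
\item {[ABC]} N. Alikakos, P. Bates and X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \textit{Arch. Rational Mech. Anal.} \textbf{128} (1994).
\item {[BBR]} L. Bertini, P. Butt\`a and B. R\"udiger, Interface dynamics and Stefan problem from a microscopic conservative model. \textit{Rend. Mat. Appl.} \textbf{19} (1999).
\item {[C]} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation. \textit{J. Differential Geom.} \textbf{44} (1996).
\item {[CIV]} M. Campanino, D. Ioffe and Y. Velenik, Ornstein--Zernike theory for finite range Ising models above $T_c$. \textit{Probab. Theory Relat. Fields} \textbf{125} (2003).
\item {[dG]} P.-G. de Gennes, Reptation of a polymer chain in the presence of fixed obstacles. \textit{J. Chem. Phys.} \textbf{55} (1971).
\item {[DKS]} R. Dobrushin, R. Koteck\'y and S. Shlosman, \textit{Wulff Construction: A Global Shape from Local Interaction}. AMS, 1992.
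\item {[DMOW]} D. Dizdar, G. Menz, F. Otto and T. Wu, The quantitative hydrodynamic limit of the Kawasaki dynamics. arXiv:1807.09850.
\item {[DOPT]} A. De Masi, E. Orlandi, E. Presutti and L. Triolo, Glauber evolution with Kac potentials I. \textit{Nonlinearity} \textbf{7} (1994).
\item {[FFG]} R. Fern\'andez, P. Ferrari and N. Garcia, Loss network representation of Peierls contours. \textit{Ann. Probab.} \textbf{29} (2001).
\item {[FHLS]} J. Fischer, S. Hensel, T. Laux and T. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation. arXiv:2404.02682.
\item {[FM]} M. Fathi and G. Menz, Hydrodynamic limit for conservative spin systems with super-quadratic, partially inhomogeneous single-site potential. arXiv:1405.3327.
\item {[Ge]} H.-O. Georgii, \textit{Canonical Gibbs Measures}. Lecture Notes in Math. \textbf{760}, Springer, 1979.
\item {[GG]} S. Ganguly and R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.
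\item {[GL]} G. Giacomin and J. Lebowitz, Phase segregation dynamics in particle systems with long range interactions II: Interface motion. \textit{SIAM J. Appl. Math.} \textbf{58} (1998).
\item {[GOVW]} N. Grunewald, F. Otto, C. Villani and M. Westdickenberg, A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{45} (2009).
\item {[GPV]} M. Guo, G. Papanicolaou and S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions. \textit{Commun. Math. Phys.} \textbf{118} (1988).
\item {[HH]} P. Hohenberg and B. Halperin, Theory of dynamic critical phenomena. \textit{Rev. Mod. Phys.} \textbf{49} (1977).
\item {[KMN]} Y. Kwon, G. Menz and K. Nam, Hydrodynamic limit of the Kawasaki dynamics on the 1D-lattice with strong, finite-range interaction. arXiv:2010.01266.
\item {[KP]} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models. \textit{Commun. Math. Phys.} \textbf{103} (1986).
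\item {[LST]} H. Lacoin, F. Simenhaus and F. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow. \textit{J. Eur. Math. Soc.} \textbf{16} (2014).
\item {[MO]} G. Menz and F. Otto, Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. \textit{Ann. Probab.} \textbf{41} (2013).
\item {[MS]} W. Mullins and R. Sekerka, Morphological stability of a particle growing by diffusion or heat flow. \textit{J. Appl. Phys.} \textbf{34} (1963).
\item {[PV]} C.-E. Pfister and Y. Velenik, Interface, surface tension and reentrant pinning transition in the 2D Ising model. \textit{Commun. Math. Phys.} \textbf{204} (1999).
\item {[R]} F. Rezakhanlou, Hydrodynamic limit for a system with finite range interactions. \textit{Commun. Math. Phys.} \textbf{129} (1990).
\item {[S]} H. Spohn, Interface motion in models with stochastic dynamics. \textit{J. Stat. Phys.} \textbf{71} (1993).
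\end{itemize}

\end{document}
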